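\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tO}{\tilde{O}}
\newcommand{\tT}{\tilde{\Theta}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}
\title{The Quantum Query Complexity of\\ Maximum Flows and Minimum $s$-$t$-Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2021, Apers, Auza and Lee showed that a quantum algorithm can compute the size of a minimum $s$-$t$-cut of a simple graph on $n$ vertices with $\tO(n^{11/6})$ queries, where $\tO$ hides logarithmic factors. An improvement to $\tO(n^{7/4})$ was announced recently, while the best lower bound is $\Omega(n^{3/2})$.

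We close this gap: the quantum query complexity of the problem is $\tT(n^{3/2})$, both for adjacency lists and for adjacency matrices. With adjacency lists, $\tO(n^{3/2})$ queries even determine all minimum $s$-$t$-cuts for all pairs $s,t$, and hence a Gomory-Hu tree. The proof extends the counting argument behind the contraction-based sparsifier of Lo, Schmidt and Thorup from the minimum degree to all degrees at once.

With adjacency matrices, a similar count along a chain of nested cuts also handles directed graphs with integer capacities. We find a maximum flow and a minimum cut with $\tO(n\sqrt{n+F})$ queries, where $F$ is the value of the flow. This is optimal up to logarithmic factors throughout the range $1 \le F \le n^2$.
\end{abstract}

\section{Introduction}
Maximum flows and minimum $s$-$t$-cuts are among the most basic objects of combinatorial optimization. A classical algorithm has to read a constant fraction of a dense graph merely to decide whether $s$ and $t$ are connected. A quantum algorithm may query the graph in superposition and can do with much less. For connectivity~\cite{DHHM}, edge-connectivity~\cite{AL} and bipartite matching~\cite{BBEMN}, the number of quantum queries needed to the adjacency matrix of a simple graph is known to be $\tT(n^{3/2})$. For maximum flows and minimum $s$-$t$-cuts, the right exponent has remained open.

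In this paper, we prove that it is $3/2$ as well. The obstacle is that a maximum flow of a simple graph may need $\Theta(n^{3/2})$ edges, each of which lies in some minimum $s$-$t$-cut, and that an unstructured search for this many edges costs $\Theta(n^{7/4})$ queries. We overcome it by counting the vertices that lie between small cuts, which tells the algorithm where to search.

\subsection{Previous Work}
The study of graph connectivity in the quantum query model goes back to D\"urr, Heiligman, H{\o}yer and Mhalla~\cite{DHHM}. Ambainis and \v{S}palek~\cite{AS} gave quantum algorithms for matchings and network flows in 2006, but on dense graphs their bound for flows exceeds the $n^2$ queries that reveal the whole input. Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai~\cite{BBEMN} settled the special case of bipartite matching with a cutting-plane method that discovers only $\tO(n)$ edges. We are not aware of any $o(n^2)$ bound for maximum flows in dense directed graphs, even with unit capacities.

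More is known about cuts in undirected graphs. Apers and de Wolf~\cite{AW} showed how to compute a cut sparsifier of a graph with $m$ edges using $\tO(\sqrt{mn})$ queries, and Apers and Lee~\cite{AL} applied this to global min-cuts. Following the classical approach of Rubinstein, Schramm and Weinberg~\cite{RSW}, Apers, Auza and Lee~\cite{AAL} computed the size $F$ of a minimum $s$-$t$-cut of a simple graph with $\tO(\sqrt{m}\,n^{5/6})$ adjacency list queries, which is $\tO(n^{11/6})$. A recent report of Senge~\cite[Section~10.33.11]{Senge} announces the bound $\tO(\sqrt{mn}+n(mF)^{1/4})$, which is $\tO(n^{7/4})$, and the bound $\tO(n^{3/2})$ for graphs of minimum degree $\Omega(n)$. It also records a lower bound of $\Omega(n^{3/2})$.

Our starting point is contraction-based sparsification, which is due to Kawarabayashi and Thorup~\cite{KT}. Lo, Schmidt and Thorup~\cite{LST} gave a short counting proof that a simple graph of minimum degree $\delta$ can be contracted to $O(n/\delta)$ vertices and $O(n)$ edges without losing a non-trivial min-cut. Abboud, Krauthgamer and Trabelsi~\cite{AKT} considered \emph{friendly} cuts, in which no vertex has more than $3/5$ of its edges in the cut. They showed that a contraction with $\tO(n\sqrt{w})$ edges preserves all friendly cuts of size at most $w$. Kenneth-Mordoch and Krauthgamer~\cite{KK} proved that a sparsifier of this kind, together with the vertex degrees, encodes the minimum $s$-$t$-cuts of all pairs.

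\subsection{Our Results}
We begin with a sparsifier whose size bound is sensitive to degrees. The longer the adjacency lists in which an edge is hidden, the fewer such edges survive.

\begin{theorem}\label{thm:sparsifier}
Let $G$ be a simple graph on $n$ vertices and let $w \geq 1$. Then $G$ has a contraction that preserves all friendly cuts of size at most $w$ and keeps, for every $D \geq 1$, only $O(nw/D)$ edges whose endvertices both have degree at least $D$ in $G$. In particular, it keeps $O(n\sqrt{w})$ edges in total.
\end{theorem}

As non-trivial min-cuts are friendly, the case $D=w=\delta$ is the edge bound of~\cite{LST}. The total bound removes the logarithmic factors from the size bound of~\cite{AKT}. We next show that the surviving edges can be found with few queries.

\begin{theorem}\label{thm:list}
Let $G$ be a simple graph with $n$ vertices and $m$ edges, given by adjacency lists. A minimum $s$-$t$-cut of $G$ and its size $F$ can be found with $\tO(\sqrt{mn}+n\sqrt{F+1})$ quantum queries. Moreover, $\tO(n^{3/2})$ quantum queries suffice to determine all minimum $s$-$t$-cuts for all pairs $s,t$, and a Gomory-Hu tree of $G$.
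\end{theorem}

Our main result concerns adjacency matrices. It allows directions and capacities, and it returns the flow itself.

\begin{theorem}\label{thm:flow}
Let $G$ be a directed graph on $n$ vertices, given by its matrix of non-negative integer capacities. A maximum $s$-$t$-flow and a minimum $s$-$t$-cut of $G$ can be found with $\tO(n\sqrt{n+F})$ quantum queries, where $F$ is the value of the flow.
\end{theorem}

Neither algorithm needs to know $F$ in advance. For unit capacities we have $F<n$, so that a maximum set of edge-disjoint $s$-$t$-paths can be found with $\tO(n^{3/2})$ queries. Section~\ref{sec:tightness} contains the matching lower bounds, and we obtain the following.

\begin{corollary}\label{cor:main}
Computing the size of a minimum $s$-$t$-cut of a simple graph has quantum query complexity $\tT(n^{3/2})$, both for adjacency lists and for adjacency matrices. For capacity matrices of directed graphs with $F \leq w$, where $w \geq 1$, computing $F$, a maximum flow and a minimum cut has quantum query complexity $\tT(\min\{n^2,\,n\sqrt{n+w}\})$.
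\end{corollary}

All of these bounds count queries only. We make no claim about the time spent between two queries.

\subsection{Technical Overview}
Lo, Schmidt and Thorup~\cite{LST} arrange the relevant cuts in a tree and bound its size by two counts. First, the leaves own disjoint vertex sets, which are large because the graph is simple. Second, the nested cuts along a path of the tree enclose disjoint vertex sets, and a set $W$ has room for only $|W|^2$ edges. The surviving edges are then covered by the few cuts of the tree. Minimum $s$-$t$-cuts have no cactus representation, but both counts remain useful.

In Section~\ref{sec:contraction} we count leaves. For every scale $D$, we build a tree of $O(n/D)$ cuts of size $O(w)$ and contract most vertices of degree at least $D$ in each leaf. The vertices that are loosely attached to their leaf are left out, as in~\cite{KT,AKT}. The vertices of degree about $D$ have $O(nD)$ list entries, of which we need $O(nw/D)$. A quantum search costs the square root of the product, so $D$ cancels. As in~\cite{RSW,AAL}, a cut sparsifier tells us what to contract.

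In Section~\ref{sec:flow} we count along a path. Directed graphs have no cut sparsifiers, so we take the nested cuts from the centroid of a distribution on the fractional cuts of the graph known so far. This is a smoothed form of the cutting-plane method used in~\cite{BBEMN}. Some small cut of this chain has few vertices near it at every scale, a count that is also related to the layer argument of Even and Tarjan~\cite{ET}. We measure the length of an arc by the number of positions it spans in the chain, as is done in~\cite{BBST} for a different vertex order. At the chosen cut, at most $j$ vertex pairs have length $j$, and an arc of length $j$ makes progress proportional to $j$. It therefore suffices to search one random pair of every length, apart from single arcs that make enough progress on their own. The search for those is amortized as in~\cite{LL,BBEMN}.

\section{Preliminaries}
A \emph{simple graph} is undirected and unweighted and has no loops or parallel edges. For a graph $G=(V,E)$, a \emph{cut} is a set $\emptyset \neq S \subsetneq V$. Its \emph{sides} are $S$ and $V-S$, and its \emph{size} $d_G(S)$ is the number (in a weighted graph, the total weight) of edges that \emph{cross} it, that is, join its sides. We write $d(v)$ for the degree of a vertex $v$ in $G$. An \emph{$s$-$t$-cut} is a cut that contains $s$ but not $t$, and $\lambda(s,t)$ is the least size of such a cut. A vertex $v$ is \emph{loose} for $S$ if more than $\frac35 d(v)$ of its edges cross $S$. Thus, a cut is friendly if it has no loose vertex. A contraction \emph{preserves} a cut if it does not identify two vertices on different sides.

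A \emph{Gomory-Hu tree} is a weighted tree on $V$ such that deleting any tree edge $st$ leaves the sides of a minimum $s$-$t$-cut of $G$, whose size is the weight of $st$. Every graph has one~\cite{GH}.

A directed graph is given by capacities $c\colon V\times V \to \mathbb{Z}_{\geq 0}$, and an \emph{arc} is a pair of positive capacity. Here a pair $(u,v)$ \emph{crosses} $S$ if $u \in S$ and $v \notin S$, and $c(S)$ is the total capacity of these pairs. A simple graph is the case of symmetric capacities in $\{0,1\}$.

In the \emph{matrix model}, a query returns $c(u,v)$ for a given pair. In the \emph{list model}, a query returns $d(v)$ or the $i$-th neighbor of $v$, where the lists are in arbitrary order. Queries may be made in superposition. When we say that a task can be solved with a certain number of queries, we mean that with probability $1-O(1/n)$ the algorithm stops within that number and is correct. The notations $\tO$ and $\tT$ hide factors polynomial in $\log n$.

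We use three known tools. The first one is Grover search.

\begin{lemma}[\cite{BBHT,DHHM}]\label{lem:search}
Consider a list of $N \leq n^{O(1)}$ bits, each of which can be evaluated with $O(1)$ queries. The following can be done with error probability at most $n^{-10}$.
\begin{enumerate}[label=(\alph*)]
\item Given $k \geq 1$, find $k$ ones, or all ones if there are fewer, with $\tO(\sqrt{kN})$ queries.
\item Find the first one, or report that there is none, with $\tO(\sqrt{j+1})$ queries, where $j$ is the number of leading zeros of the list.
\end{enumerate}
\end{lemma}

Part~(b) follows from Part~(a) with $k=1$ by searching prefixes of doubling length and then bisecting.

\begin{lemma}[\cite{AW}]\label{lem:AW}
In the list model, $\tO(\sqrt{mn}+n)$ quantum queries suffice to find a weighted graph $H$ on $V$ such that $\frac23 d_G(S) \leq d_H(S) \leq \frac43 d_G(S)$ for every cut $S$.
\end{lemma}

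The third tool is Gr\"unbaum's inequality for log-concave distributions.

\begin{lemma}[\cite{LV}]\label{lem:grunbaum}
For a probability distribution on $\mathbb{R}^p$ with a log-concave density, every closed halfspace that contains the centroid has probability at least $1/\mathrm{e}$.
\end{lemma}

\section{Contraction-Based Sparsification at Every Degree}\label{sec:contraction}
Let $G=(V,E)$ be a simple graph and let $w \geq 1$. Let $\mathcal{S}$ be any family of cuts that contains all cuts of size at most $w$ and only cuts of size at most $2w$. A \emph{scale} is a power of two $D$ with $1 \leq D \leq n$. For every scale $D$, we carry out the following construction.

\begin{enumerate}[label=(\roman*)]
\item Start with the partition $\{V\}$. As long as there are a part $C$ and a cut $S \in \mathcal{S}$ such that $|C \cap S| \geq D/8$ and $|C-S| \geq D/8$, replace $C$ with these two sets. Let $\mathcal{P}_D$ be the final partition, and let $b_D(v)$ be the number of edges at $v$ that leave the part of $v$.
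\item Choose a set $V_D$ of vertices of degree at least $D$. It must contain every such vertex $v$ with $b_D(v) \leq d(v)/8$, and no vertex $v$ with $b_D(v) > d(v)/4$.
\end{enumerate}

The sets $C \cap V_D$ for all scales $D$ and all $C \in \mathcal{P}_D$ are called \emph{cores}. Cores of different scales may overlap. An edge is \emph{inner} if some core contains both of its endvertices, and \emph{outer} otherwise. The freedom in the choice of $\mathcal{S}$ and $V_D$ will allow us to work with estimates.

\begin{lemma}\label{lem:core}
Let $S \in \mathcal{S}$, and let $u$ and $v$ be vertices of a common core. Then $S$ separates $u$ from $v$ if and only if exactly one of them is loose for $S$.
\end{lemma}
\begin{proof}
Let the core be $C \cap V_D$. Since~(i) has stopped, some side $Z$ of $S$ contains fewer than $D/8$ vertices of $C$. At least $\frac34 d(u)$ edges join $u$ to vertices of $C$. As $G$ is simple, fewer than $D/8 \leq d(u)/8$ of them have their other endvertex in $Z$. Hence, more than $\frac58 d(u)$ neighbors of $u$ lie outside $Z$. If $u \in Z$, then $u$ is loose, because $\frac58>\frac35$. If $u \notin Z$, fewer than $\frac38 d(u)$ of its edges cross $S$, so $u$ is not loose. In the same way, $v$ is loose if and only if $v \in Z$.
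\end{proof}

\subsection{Proofs of Theorems~\ref{thm:sparsifier} and~\ref{thm:list}}
Both theorems rest on the following count, whose proof we postpone to Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
For every scale $D$, at most $272\,nw/D$ outer edges have two endvertices of degree at least $D$.
\end{lemma}

To obtain Theorem~\ref{thm:sparsifier}, contract all inner edges. By Lemma~\ref{lem:core}, no inner edge crosses a friendly cut of size at most $w$, so these cuts are preserved. Only outer edges survive, and Lemma~\ref{lem:key} gives the bound $O(nw/D)$ after rounding $D$ down to a power of two. Say that an edge \emph{belongs} to the scale $D$ if the smaller degree of its endvertices lies in $[D,2D)$. At most $\min\{2nD,\,272\,nw/D\}$ outer edges belong to $D$. We use the first bound for $D \leq \sqrt{w}$ and the second for $D>\sqrt{w}$. Both geometric series sum to $O(n\sqrt{w})$, which proves Theorem~\ref{thm:sparsifier}.

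For Theorem~\ref{thm:list}, we first show that the cores and all outer edges can be found with $\tO(\sqrt{mn}+n\sqrt{w})$ queries. We query all degrees, compute the graph $H$ of Lemma~\ref{lem:AW} and set $\mathcal{S} := \{S : d_H(S) \leq \frac43 w\}$. This family is as required, and it determines the partitions $\mathcal{P}_D$ without further queries. For every scale $D$ and every vertex $v$ of degree at least $D$, we sample $O(\log n)$ random neighbors of $v$. We put $v$ into $V_D$ if at most a fraction $3/16$ of the samples lie outside the part of $v$. By Hoeffding's inequality, all sets $V_D$ satisfy~(ii) with probability $1-O(1/n)$.

Now fix a scale $D$. The lists of the vertices with degree in $[D,2D)$ have at most $2nD$ entries. As all cores and degrees are known, one query tells whether such an entry is an outer edge that belongs to $D$. By Lemma~\ref{lem:key}, this holds for at most $544\,nw/D$ entries. Lemma~\ref{lem:search}(a) finds all of them with
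\[
\tO\Bigl(\sqrt{nD \cdot nw/D}\Bigr)=\tO(n\sqrt{w})
\]
queries. There are $O(\log n)$ scales, so we obtain all outer edges within the claimed bound. We then also know the number $\iota(v)$ of inner edges at every vertex $v$, since we know $d(v)$.

We next recover minimum cuts from these data. As in~\cite{KK}, the point is that only the two terminals can be loose. Fix $s \neq t$. Call a pair $(S,Y)$ \emph{feasible} if $S$ is an $s$-$t$-cut, $Y \subseteq \{s,t\}$, and for every core $X$ the set $X-Y$ lies on one side of $S$. The \emph{value} of the pair is the number of outer edges that cross $S$ plus $\sum_{v \in Y}\iota(v)$. Feasibility and value can be determined without queries. Every inner edge that crosses $S$ has an endvertex in $Y$, so the value is at least $d_G(S)$.

Conversely, suppose that $\lambda(s,t) \leq w$, let $S$ be any minimum $s$-$t$-cut, and let $Y$ be its set of loose vertices. Then $S \in \mathcal{S}$. Moving a loose vertex to the other side decreases the number of crossing edges, so $Y \subseteq \{s,t\}$. By Lemma~\ref{lem:core}, $(S,Y)$ is feasible. The same lemma shows that if $Y=\{s,t\}$, then no core contains both $s$ and $t$, as $S$ separates them. Hence, every inner edge at a vertex of $Y$ has exactly one loose endvertex and crosses $S$. The value of $(S,Y)$ is therefore exactly $d_G(S)$.

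It follows that $\lambda(s,t) \leq w$ if and only if some feasible pair has value at most $w$. In that case, the least value is $\lambda(s,t)$, and the cuts of the pairs that attain it are precisely the minimum $s$-$t$-cuts. Trying $w=1,2,4,\dots$ until this case occurs gives the first claim of Theorem~\ref{thm:list}; the graph $H$ is computed only once.

For the second claim, take $w:=n$. Since $G$ is simple, $\lambda(s,t)<n$ for all pairs. Our queries do not depend on $s$ and $t$, so they determine all minimum $s$-$t$-cuts and their sizes for all pairs at once. This suffices to decide which weighted trees on $V$ are Gomory-Hu trees.

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}
Record the splits of~(i) in a binary tree. Its leaves are the parts of $\mathcal{P}_D$, and each internal node is labeled with the cut of $\mathcal{S}$ that was used there. The leaves are disjoint and have at least $D/8$ vertices each. Hence, there are at most $8n/D$ leaves and fewer internal nodes. Every edge between two different parts crosses the cut at their lowest common ancestor, and this cut has size at most $2w$. So there are at most $16\,nw/D$ such edges, and $\sum_v b_D(v) \leq 32\,nw/D$.

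Consider any other outer edge whose endvertices have degree at least $D$. It lies inside a part but not inside a core, so one of its endvertices $v$ is not in $V_D$. By~(ii), $d(v)<8\,b_D(v)$. The number of these edges is thus at most $8\sum_v b_D(v) \leq 256\,nw/D$. Adding the two bounds proves the lemma.

\subsection{Tightness}\label{sec:tightness}
For Theorem~\ref{thm:sparsifier}, let $q:=\lfloor\sqrt{w}\rfloor$ and let $n \geq 4q$ be a multiple of $2q$. Arrange $n/(2q)$ cliques $K_{2q}$ in a row, and join the second half of each clique completely to the first half of the next. The cuts between consecutive cliques are friendly and have size $q^2 \leq w$, so $\Omega(n\sqrt{w})$ edges have to be kept.

The query lower bounds are known or standard (see~\cite{DHHM,AL,Senge}), and we include them for completeness. We use that distinguishing the strings $z \in \{0,1\}^N$ of Hamming weight $|z|=k-1$ from those of weight $k$ takes $\Omega(\sqrt{kN})$ quantum queries if $1 \leq k \leq N/2$~\cite{NW}. Let $N=q^2$, and index $z$ by the pairs $i,j \in \{1,\dots,q\}$.

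For simple graphs, we use edge switchings in the manner of Eden and Rosenbaum~\cite{ER}. Take vertices $a_i,a'_i,b_i,b'_i$ for $1 \leq i \leq q$. Join $s$ to all $a_i,a'_i$, and join $t$ to all $b_i,b'_i$. If $z_{ij}=0$, add the edges $a_ia'_j$ and $b_ib'_j$; otherwise, add $a_ib'_j$ and $b_ia'_j$. These edges occupy position $j$ in the lists of $a_i,b_i$ and position $i$ in the lists of $a'_j,b'_j$. In both models, the answer to a query thus depends on at most one bit of $z$. The cut formed by $s$ and all $a_i,a'_i$ has size $2|z|$. Every other $s$-$t$-cut splits one of its sides, and therefore has size at least $q-|z|$, as $K_{q,q}$ is $q$-edge-connected. So $\lambda(s,t)=2|z|$ whenever $|z| \leq q/3$, and $k:=\lfloor q/3\rfloor$ gives the lower bound $\Omega(n^{3/2})$.

For directed graphs, set $c(s,a_i):=c(b_j,t):=q$ and $c(a_i,b_j):=z_{ij}$, and let all other capacities be zero. Then $F=|z|$, and $k:=\lfloor\min\{w,q^2/2\}\rfloor$ gives the lower bound $\Omega(\min\{n^2,n\sqrt{w}\})$ for inputs with $F \leq w$. Finally, deciding whether $s$ and $t$ are connected takes $\Omega(n^{3/2})$ matrix queries~\cite{DHHM}, and a new source joined to $s$ by a unit arc ensures $F \leq 1$. Together with Theorems~\ref{thm:list} and~\ref{thm:flow} and the trivial upper bound $n^2$, this proves Corollary~\ref{cor:main}.

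\section{Maximum Flows in Directed Graphs}\label{sec:flow}
We now prove Theorem~\ref{thm:flow}. It suffices to use $\tO(n\sqrt{n+w})$ queries, with error probability $O(n^{-2})$, under the assumption that
\begin{equation}\label{eq:promise}
n \geq 3, \text{ and $F$ and all capacities are at most a given integer $w$ with } 1 \leq w \leq n^2.
\end{equation}
Indeed, for a general input we try $w=1,2,4,\dots$. In each attempt, we truncate all capacities at $w$ and add a new source with a single arc of capacity $w$ to $s$. The new graph satisfies~\eqref{eq:promise} and has flow value $\min\{F,w\}$. Once this value is less than $w$, a minimum cut is crossed neither by the new arc nor by a truncated one, so we have solved the original problem. This happens for some $w \leq \max\{1,2F\}$. If $w$ exceeds $n^2$ first, then $F \geq n^2/2$, and we can afford to read the whole matrix.

The algorithm maintains a set $K$ of \emph{known} arcs, whose capacities it has read. Initially, $K=\emptyset$. Let $c_K(S)$ be the total capacity of the known arcs that cross $S$, and let $\lambda_K$ be the minimum of $c_K(S)$ over all $s$-$t$-cuts. By the max-flow min-cut theorem, the known arcs carry a flow of value $\lambda_K$.

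There is one \emph{phase} for every power of two $\Delta$ with $1 \leq \Delta \leq w$, in decreasing order. We will ensure that
\begin{equation}\label{eq:invariant}
F<\lambda_K+2\Delta \quad\text{at the start of phase $\Delta$.}
\end{equation}
This holds in the first phase, where $F \leq w<2\Delta$. A phase consists of \emph{rounds}, each of which runs through Steps~1 to~4 below. To describe them, let
\[
Q:=\{x \in [0,1]^V : x_s=0,\ x_t=1\}
\quad\text{and}\quad
h_K(x):=\sum_{(u,v) \in K}c(u,v)\max\{0,x_v-x_u\}.
\]
We regard $Q$ as the unit cube of dimension $n-2$. Every $x \in Q$ defines the chain of $s$-$t$-cuts $S_r(x):=\{v : x_v \leq r\}$ for $0 \leq r<1$, and
\begin{equation}\label{eq:chain}
h_K(x)=\int_0^1 c_K(S_r(x))\,dr.
\end{equation}
Hence, the convex function $h_K$ has minimum $\lambda_K$ on $Q$. Set
\[
\eta:=4n/\Delta \quad\text{and}\quad Z_K:=\int_Q \exp(-\eta h_K(x))\,dx.
\]
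Let $\pi_K$ be the distribution on $Q$ with the log-concave density $\exp(-\eta h_K)/Z_K$, and let $y \in Q$ be its centroid. The following estimate is essentially due to Kalai and Vempala~\cite{KV}.

\begin{lemma}\label{lem:centroid}
$h_K(y) \leq \lambda_K+\Delta/4$.
\end{lemma}
\begin{proof}
Let $g:=h_K-\lambda_K$, let $x^* \in Q$ satisfy $g(x^*)=0$, and let $0<\alpha<1$. The map $x \mapsto x^*+\alpha(x-x^*)$ sends $Q$ into $Q$, and $g(x^*+\alpha(x-x^*)) \leq \alpha g(x)$ by convexity. Therefore $\int_Q\exp(-\eta g) \geq \alpha^{n-2}\int_Q\exp(-\alpha\eta g)$. With expectations taken over $\pi_K$, Jensen's inequality gives
\[
\alpha^{-(n-2)} \geq \Ex\exp\bigl((1-\alpha)\eta g\bigr) \geq \exp\bigl((1-\alpha)\eta\,\Ex g\bigr).
\]
Taking logarithms, dividing by $1-\alpha$ and letting $\alpha \to 1$ yields $\eta\,\Ex g \leq n-2$. As $g$ is convex, $g(y) \leq \Ex g \leq n/\eta=\Delta/4$.
\end{proof}

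Number the vertices $v_1,\dots,v_n$ such that $y_{v_1} \leq \dots \leq y_{v_n}$. For $j \geq 1$, the pair $(v_p,v_{p+j})$ has \emph{length} $\ell(v_p,v_{p+j}):=j$. We now count the vertices along the chain of $y$.

\begin{lemma}\label{lem:lean}
There is an $s$-$t$-cut $S=\{v_1,\dots,v_i\}$ such that $c_K(S)<\lambda_K+\Delta/2$ and every pair $(u,v)$ that crosses $S$ satisfies $y_v-y_u \geq \ell(u,v)/(8n)$.
\end{lemma}
\begin{proof}
Call an interval $[y_u,y_v]$ with $y_u<y_v$ \emph{crowded} if more than $8n(y_v-y_u)$ vertices have their $y$-value in it. Choose an inclusion-minimal family of crowded intervals that has the same union as all of them. No point lies in three of its members, as one of those would be covered by the other two. So every vertex is counted at most twice, and the union has measure at most $2n/(8n)=1/4$.

The function $r \mapsto c_K(S_r(y))-\lambda_K$ is non-negative. By~\eqref{eq:chain} and Lemma~\ref{lem:centroid}, its integral is at most $\Delta/4$. It is thus at least $\Delta/2$ only on a set of measure at most $1/2$. Hence, some $r \in [0,1)$ lies neither in this set nor in a crowded interval. Let $S:=S_r(y)$. If $(u,v)$ crosses $S$, then $y_u \leq r<y_v$, so $[y_u,y_v]$ is not crowded. It contains the values of at least $\ell(u,v)$ vertices, which gives the claim.
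\end{proof}

\begin{enumerate}
\item Determine $y$, the vertex order and a cut $S=\{v_1,\dots,v_i\}$ as in Lemma~\ref{lem:lean}. This needs no queries. Let $U$ be the set of pairs that cross $S$ and are not in $K$.
\end{enumerate}

The \emph{gain} of a set $A \subseteq U$ is $\sum_{e \in A}c(e)\ell(e)$. A round is \emph{successful} if it adds a set of gain at least $\Delta/32$ to $K$. Other rounds will leave $K$ unchanged.

\begin{lemma}\label{lem:rounds}
A phase that satisfies~\eqref{eq:invariant} has $O(n\log n)$ successful rounds.
\end{lemma}
\begin{proof}
Suppose that a successful round adds $A$, and consider the affine function $f(x):=\sum_{(u,v) \in A}c(u,v)(x_v-x_u)$ on $Q$. Then $h_{K \cup A} \geq h_K+\max\{0,f\}$. Lemma~\ref{lem:lean} gives
\[
\eta f(y) \geq \frac{4n}{\Delta}\cdot\frac{1}{8n}\cdot\frac{\Delta}{32}=\frac{1}{64}.
\]
By Lemma~\ref{lem:grunbaum}, a random point $x$ from $\pi_K$ satisfies $f(x) \geq f(y)$ with probability at least $1/\mathrm{e}$. Hence,
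\[
\frac{Z_{K \cup A}}{Z_K} \leq \Ex\exp\bigl(-\eta\max\{0,f\}\bigr) \leq 1-\frac{1-\exp(-1/64)}{\mathrm{e}} \leq 1-\frac{1}{200}.
\]

It remains to bound the range of $Z_K$ during the phase. At its start, \eqref{eq:invariant} gives $Z_K \leq \exp(-\eta\lambda_K) \leq \exp(-\eta F+8n)$. For a lower bound, let $x^* \in Q$ be the indicator vector of the side of $t$ in a minimum $s$-$t$-cut of $G$. Then $h_K(x^*) \leq F$ for every $K$. The points $x \in Q$ with $\|x-x^*\|_\infty \leq n^{-5}$ have volume at least $n^{-5n}$. By~\eqref{eq:promise}, all capacities sum to at most $n^4$, so these points satisfy $h_K(x) \leq F+2/n$. As $\eta \leq 4n$, we always have $Z_K \geq n^{-5n}\exp(-\eta F-8)$. The number of successful rounds is thus at most $200\,(5n\ln n+8n+8)$.
\end{proof}

We first look for a single arc of sufficient gain. A \emph{test} $(e,a)$ consists of a vertex pair $e$ and a power of two $a$ with $1 \leq a \leq w$. It is \emph{positive} if $c(e) \geq a$, and \emph{negative} otherwise. Throughout all phases, the algorithm remembers the tests that it has found to be negative.

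\begin{enumerate}[resume]
\item For $e \in U$, let $a(e) \geq 1$ be the least power of two with $a(e)\ell(e) \geq \Delta/32$. List, in any order, the tests $(e,a(e))$ with $e \in U$ that are not yet known to be negative. Search for the first positive one by Lemma~\ref{lem:search}(b), and remember all tests before it as negative (all listed tests, if there is no positive one). If a positive test $(e,a(e))$ is found, read $c(e)$, add $e$ to $K$ and start the next round.
\end{enumerate}

A round that ends in Step~2 is successful. Otherwise, $c(e)<a(e)$ for all $e \in U$. If $a(e)=1$, this means $c(e)=0$. If $a(e)>1$, the minimality of $a(e)$ gives $a(e)\ell(e)<\Delta/16$. In both cases,
\begin{equation}\label{eq:light}
c(e)\ell(e)<\Delta/16 \quad\text{for all } e \in U.
\end{equation}

\begin{enumerate}[resume]
\item Make up to $\lceil 10\log_2 n\rceil$ independent trials of the following kind. For every length $j=1,\dots,n-1$, choose $p \in \{i-j+1,\dots,i\}$ uniformly and independently. Put $(v_p,v_{p+j})$ into a set $R$ if this pair exists and lies in $U$. For every power of two $b$ with $1 \leq b<n$, apply Lemma~\ref{lem:search}(a) to the pairs of $R$ with length in $[b,2b)$, in order to find $\lceil\Delta/b\rceil$ arcs among them, or all arcs if there are fewer. Read the capacities of the arcs found. If their total gain is at least $\Delta/32$, add them to $K$ and start the next round.
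\end{enumerate}

The set $R$ has at most $b$ pairs with length in $[b,2b)$. The search among them takes $\tO(\sqrt{b\lceil\Delta/b\rceil})=\tO(\sqrt{\Delta+b})$ queries. It returns at most $\min\{b,\lceil\Delta/b\rceil\} \leq \sqrt{\Delta+b}$ arcs, so reading them costs no more than that. Step~3 thus takes $\tO(\sqrt{n+w})$ queries.

\begin{lemma}\label{lem:sample}
Suppose that a round reaches Step~3 and that $\mu:=\sum_{e \in U}c(e) \geq \Delta/2$. Then, apart from search errors, the round is successful with probability at least $1-n^{-10}$.
\end{lemma}
\begin{proof}
Consider one trial. Let $X$ be the gain of $R$, and let $X_j$ be the contribution of length $j$. Every $e \in U$ lies in $R$ with probability $1/\ell(e)$, so $\Ex X=\mu$. The variables $X_j$ are independent, and $0 \leq X_j<\Delta/16$ by~\eqref{eq:light}. Hence, $\operatorname{Var}X \leq \sum_j\Ex X_j^2 \leq \mu\Delta/16$, and Chebyshev's inequality gives
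\[
\Pr[X \leq \mu/2] \leq \frac{\Delta}{4\mu} \leq \frac12.
\]
Suppose that $X>\mu/2 \geq \Delta/4$. If the search for some $b$ returns $\lceil\Delta/b\rceil$ arcs, these have gain at least $\Delta$, as each has capacity at least one and length at least $b$. Otherwise, all arcs of $R$ are found, and they have gain $X$. So every trial succeeds with probability at least $1/2$.
\end{proof}

\begin{enumerate}[resume]
\item If all trials fail, end the phase. If $\Delta=1$, output $S$ and a maximum flow of the known arcs.
\end{enumerate}

Say that an \emph{error} occurs if a search fails or if Step~4 is reached although $\mu \geq \Delta/2$. Assume that there is no error. Then the last cut $S$ of phase $\Delta$ satisfies
\[
F \leq c(S)=c_K(S)+\mu<\lambda_K+\Delta.
\]
For $\Delta>1$, this is~\eqref{eq:invariant} for the next phase. For $\Delta=1$, integrality gives $c(S) \leq \lambda_K \leq F$. So $S$ is a minimum $s$-$t$-cut of $G$, and the flow of value $\lambda_K$ is a maximum flow of $G$.

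There are $O(\log n)$ phases, each with one unsuccessful round. By Lemma~\ref{lem:rounds}, the algorithm therefore stops, or meets its first error, within $T=O(n\log^2 n)$ rounds. Every round makes $O(\log^2 n)$ searches, so Lemmas~\ref{lem:search} and~\ref{lem:sample} bound the probability of an error by $O(n^{-2})$.

It remains to count the queries. All executions of Step~3 together take $\tO(T\sqrt{n+w})=\tO(n\sqrt{n+w})$ queries. For Step~2, let $j_\tau$ be the number of tests that are found to be negative in round $\tau$. Such a test is never listed again, so $\sum_\tau j_\tau=O(n^2\log n)$. By Lemma~\ref{lem:search}(b) and the Cauchy-Schwarz inequality, all executions of Step~2 together take
\[
\sum_\tau\tO\bigl(\sqrt{j_\tau+1}\bigr) \leq \tO\Bigl(\sqrt{T\textstyle\sum_\tau(j_\tau+1)}\Bigr)=\tO(n^{3/2})
\]
queries. The total is $\tO(n\sqrt{n+w})$, which proves Theorem~\ref{thm:flow}.

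\end{document}
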